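# Hecke eigenvalue sums: sharp low moments at every length, and the limit law

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix an even integer $k\ge2$. For a prime $N$, let $\mathbb P_N,\mathbb E_N$ denote the harmonic probability measure on the normalized newforms $f$ of weight $k$ and level $N$. Let $\lambda_f(m)$ be their Hecke eigenvalues and $\epsilon_f=\pm1$ their root numbers.

Let $\mathbb X$ be the Sato–Tate random multiplicative function. The $\mathbb X(p)$ are independent and semicircular on $[-2,2]$, the Hecke relations hold, and the $\mathbb X(m)$ are orthonormal.

Let $w$ be either $w_1=1_{(0,1]}$ or $w_2(v)=v^{(k-1)/2}e^{-2\pi v}$, and put
$$T_f(x)=x^{-1/2}\sum_m\lambda_f(m)w(m/x),\qquad L=\min(x,N/x).$$
Thus $T_f(x)$ is $x^{-1/2}\sum_{m\le x}\lambda_f(m)$ or $x^{-k/2}f(i/x)$. Define $T_{\mathbb X}(x)$ likewise.

**Previous work.** Following Harper [H1, H2], Hamdan, Leung and Wong [HLW] proved
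$$\mathbb E_N|T_f(x)|^{2q}\ll\bigl(1+(1-q)\sqrt{\log\log 10L}\bigr)^{-q}\qquad(0\le q\le1),$$
with $N$ replaced by $N/\log N$ when $k=2$ and $w=w_1$. They also proved the analogue for $\mathbb X$. They predicted matching lower bounds for $w_2$, and for $w_1$ when $x\le\sqrt N$.

For the random model, the matching lower bound is due to Xu and Zheng [XZ] and, more generally, Leung [L]. For Dirichlet characters modulo $r$, Harper [H3] proved sharp lower bounds when $x\le r^{0.499}$ and announced them for $x\le0.99r$. Gorodetsky and Wong [GW], after Hardy [Ha], found the limit law for Steinhaus random multiplicative functions.

**Theorem 1.** *For large primes $N$, uniformly in $1\le x\le N$ and $0\le q\le1$,*
$$\mathbb E_N|T_f(x)|^{2q}\asymp_k\bigl(1+(1-q)\sqrt{\log\log 10L}\bigr)^{-q}.$$
*Moreover, $\mathbb P_N\bigl(|T_f(x)|\ge c(\log\log10L)^{-1/4}\bigr)\ge c$ for some $c=c(k)>0$.*

This proves both predictions of [HLW] on the whole range $x\le N$, and removes the logarithmic loss in weight 2.

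Put $\varphi(t)=\bigl|\int_0^\infty w(v)v^{-1/2+it}dv\bigr|$. This equals $|\frac12+it|^{-1}$ for $w_1$ and $(2\pi)^{-k/2}|\Gamma(\frac k2+it)|$ for $w_2$. Put $y_j=\exp(e^j)$ and
$$M_j(t)=\prod_{p\le y_j}\frac{1-1/p}{|1-\mathbb X(p)p^{-1/2-it}+p^{-1-2it}|^{2}},\qquad V_n=\frac{\sqrt n}{2\pi}\int_{\mathbb R}\varphi^2M_n\,dt .$$

**Theorem 2.** *The $V_n$ converge in probability to an almost surely positive variable $V$, with $\mathbb EV^q<\infty$ for $0<q<1$. Let $\mathcal N$ be an independent standard real Gaussian. Fix $0<q<1$ and put $C_q=2^q\pi^{-1/2}\Gamma(q+\frac12)\,\mathbb EV^q$.*

*(a) As $x\to\infty$,*
$$(\log\log x)^{1/4}\,T_{\mathbb X}(x)\Rightarrow\sqrt V\mathcal N,\qquad \mathbb E|T_{\mathbb X}(x)|^{2q}\sim C_q(\log\log x)^{-q/2}.$$

*(b) If $L\to\infty$ and $L=N^{o(1)}$, then*
$$(\log\log L)^{1/4}\,T_f(x)\Rightarrow\sqrt V\mathcal N,\qquad \mathbb E_N|T_f(x)|^{2q}\sim C_q(\log\log L)^{-q/2},$$
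*where $T_f$ is replaced by $\epsilon_fT_f$ if $x>\sqrt N$.*

To my knowledge, no sharp lower bound was known for Hecke eigenvalue sums of polynomial length, and neither limit law was known. I do not obtain the limit law when $L$ is a fixed power of $N$.

**Method and credit.** Comparing the sum with a barrier-adjusted Perron integral is Harper's idea [H3]. Lemma 3 uses the contraction mechanism of the fourth moment theorem [NP]. The truncation in Lemma 6 follows Aïdékon and Shi [AS].

The main new device handles $x\approx\sqrt N$, where the relevant fourth moment has off-diagonal main terms. Three finite differences in the lengths annihilate these terms. The functional equation then moves all the shifted moments into the diagonal range (§9).

## 2. Notation and a first reduction

We treat together the *family* ($\lambda=\lambda_f$) and the *model* ($\lambda=\mathbb X$, $L=x$). The symbols $\mathbf E,\mathbf P$ refer to either setting, while $\mathbb E$ and $\|\cdot\|_\nu$ refer to the model. Write $T$ for the normalized sum, multiplied by $\epsilon_f$ if $x>\sqrt N$.

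Lebesgue norms are written $|a|_\nu$, and $\hat a(u)=\frac1{2\pi}\int a(t)e^{itu}dt$. Constants may depend on $k$, on fixed cutoff functions, and on the order of a moment or derivative.

A *polynomial of length $X$* is an expression $\sum_{m\le X}c_m\lambda(m)$. Lengths multiply under products. The Hecke relations away from $N$ are the same in both settings. We use
$$\mathbb E_NP\bar Q=\mathbb EP\bar Q+O\Bigl(\frac{X\log N}N\|P\|_2\|Q\|_2\Bigr)\quad(P,Q\text{ of length }X<N),\tag{2.1}$$
$$\mathbb E_N\Bigl|\sum_{X<m\le2X}c_m\lambda_f(m)\Bigr|^2\ll\Bigl(1+\frac XN\Bigr)\sum|c_m|^2.\tag{2.2}$$
In particular, $\mathbf ET^2\ll1$.

These estimates are [HLW, Lemmas 2.5 and 2.6], which are stated for a basis including oldforms. Oldforms are harmless. Their space has bounded dimension, and an oldform of Petersson norm 1 satisfies $(\Im z)^{k/2}|h(z)|\ll N^{-1/2}$. Hecke's argument therefore gives, for its normalized coefficients,
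$$\sum_{m\le X}|a_m|^2\ll X/N,\qquad \sum_{m\le X}a_m\ll(X/N)^{1/2}\log2X.\tag{2.3}$$
So (2.1) holds for newforms. Oldforms also contribute only $O(N^{-1}\log^2N)$ to the total mass and to the second moment of $T$. Hence both theorems hold for the basis used in [HLW] as well.

Assume that $L$ is large; bounded $L$ is treated in §8. Set
$$n=\lfloor\log\log L-20\log\log\log L\rfloor,\quad y=y_n,\quad K=2n^8,\quad Z=L^{1/n^2},$$
$$\mathcal T=[-\log y,\log y],\qquad \Pi=\prod_{p\le y}(1-1/p)\asymp1/\log y .$$
Then $\log L\asymp n^{20}\log y$ and $\log Z\asymp n^{18}\log y$. Call a quantity *negligible* if it is $O(e^{-Cn})$ for every $C$. The words *smooth* and *rough*, applied to integers, refer to $y$.

Let $F(t)=\sum_{m\text{ smooth}}\lambda(m)m^{-1/2-it}$, and let $\tilde F$ be its truncation to $m\le y^K$. Rankin's trick gives
$$\sum_{m>y^K,\ m\text{ smooth}}1/m\ll e^{-K}\log y.\tag{2.4}$$

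We have $\mathbb E\prod_i\mathbb X(m_i)\ge0$ by the Hecke relations. Consequently, any series $\sum c_m\mathbb X(m)m^{-1/2}$ with $|c_m|\le1$, involving only primes up to $L^2$, has even moments at most $\prod_{p\le L^2}(1+O(1/p))=e^{O(n)}$. By interpolation, such a series is negligible in every $L^\nu$ if it is negligible in $L^2$. This applies to $F-\tilde F$.

Fix a smooth $\omega:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to 1 on $[-\frac12,\frac12]$. Define
$$G(t)=\sum_{r\text{ rough}}\frac{\lambda(r)}{\sqrt r}\Bigl(\frac Lr\Bigr)^{it}\omega\Bigl(\frac{\log(L/r)}{\log Z}\Bigr),\qquad I[a]=\frac1{2\pi}\int aG\,dt .$$

**Lemma 1.** *There is a deterministic function $\phi$ such that $\phi(-t)=\overline{\phi(t)}$, $\phi\ll(1+|t|)^{-1}$, $\phi^{(J)}\ll n^{O(1)}$, and $|\phi|\to\varphi$ uniformly as $L\to\infty$, and*
$$\mathbf E\,|T-I[\tilde F\phi1_{\mathcal T}]|^2\ll n^{-2}.$$

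*Proof.* Let $\varepsilon=n^{-2}$. Multiply $w$ by a standard smooth cutoff which rises on $[\varepsilon,2\varepsilon]$ and falls on $[1-\varepsilon,1]$ for $w_1$, or on $[1/\varepsilon,2/\varepsilon]$ for $w_2$. Call the product $\tilde w$. By (2.2) on dyadic blocks, this changes $T$ by $O(\sqrt\varepsilon+x^{-1/2})$ in $L^2$.

The Mellin transform $\tilde\Phi$ of $\tilde w$ is entire. It is $\ll n^{O(1)}(1+|s|)^{-6}$ for $-1\le\Re s\le2$, and $\ll1/|s|$ on $\Re s=\frac12$. The functional equation is
$$L(f,1-s)=\epsilon_fN^{s-1/2}\gamma(s)L(f,s),\qquad\gamma(s)=(2\pi)^{1-2s}\frac{\Gamma(s+\frac{k-1}2)}{\Gamma(1-s+\frac{k-1}2)}.\tag{2.5}$$
Put $\Phi=\tilde\Phi$ if $x=L$, and $\Phi(s)=\gamma(s)\tilde\Phi(1-s)$ otherwise. Then $\Phi\ll n^{O(1)}(1+|s|)^{-3}$ for $0\le\Re s\le2$, and $\phi(t)=\Phi(\frac12+it)$ has the stated properties.

By Mellin inversion and (2.5), the smoothed sum is
$$\sum_m\frac{\lambda(m)}{\sqrt m}\hat\phi\Bigl(\log\frac Lm\Bigr)=\frac1{\sqrt L}\sum_m\lambda(m)w^*\Bigl(\frac mL\Bigr),\qquad w^*(v)\ll n^{O(1)}\min(1,v^{-2}).$$
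The coefficients of $I[\tilde F\phi]$ are dominated by these. They agree with them when $m\in[LZ^{-1/4},LZ^{1/4}]$ has smooth part at most $y^K$. By (2.2) and (2.4), the difference is negligible in $L^2$.

Finally, $\mathbf E|\tilde FG|^2\ll\log L$, so $t\notin\mathcal T$ contributes $O(e^{-n})$ by Minkowski's inequality. ∎

## 3. The large primes

In this section $a,b$ are deterministic, supported in $\mathcal T$, and have $\hat a,\hat b$ real. Put $\sigma(a,b)=\mathbb E\,I[a]I[b]$.

**Lemma 2.** *If $1\le\tau\le\sqrt z$, $z\ge2$, and $g$ is supported in $[-\tau,\tau]$, then for all $u$,*
$$\sum_{d>1,\ p\mid d\Rightarrow p>z}\frac{|\hat g(u-\log d)|^2}d\ll\frac{|g|_2^2}{\log z}.\tag{3.1}$$
*In particular, $\sigma(a,a)\ll\Pi|a|_2^2$. If $b$ is Lipschitz, then*
$$\sigma(a,b)=\frac\Pi{2\pi}\int a\bar b+O\Bigl(\Pi|a|_2\Bigl(\frac{|b|_2}{n^{10}}+\frac{|b'|_2}{\log Z}\Bigr)\Bigr).\tag{3.2}$$

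*Proof.* Partition $\mathbb R$ into intervals $J$ of length $1/\tau$. The upper bound sieve gives $\sum_{u-\log d\in J}1/d\ll1/(\tau\log z)$. Also,
$$\sum_J\sup_J|\hat g|^2\le\tau|\hat g|_2^2+2|\hat g|_2|\hat g'|_2\ll\tau|g|_2^2.$$
This proves (3.1).

For (3.2), use intervals of length $1/y$. For rough $r\ge L/Z$, the fundamental lemma gives $\sum_{\log r\in J}1/r=(1+O(n^{-10}))\Pi|J|$. Thus, up to the first error term,
$$\sigma(a,b)=\Pi\int\omega(u/\log Z)^2\hat a(u)\hat b(u)\,du.$$
Removing $\omega^2$ costs $O(\Pi|\hat a|_2|u\hat b|_2/\log Z)$. Now apply Plancherel. ∎

**Lemma 3.** *For each fixed integer $\nu\ge1$, with $\mu_\nu=\mathbb E\mathcal N^\nu$,*
$$\mathbb E\,I[a]^\nu=\mu_\nu\sigma(a,a)^{\nu/2}+O\Bigl(n^{O(1)}\bigl(\Pi|a|_\infty(\Pi|a|_2^2)^{(\nu-1)/2}+|a|_1^\nu/y\bigr)\Bigr).$$

*Proof.* Write $I[a]=\sum c(r)\mathbb X(r)$, so that $|c(r)|\le|a|_1r^{-1/2}$ and $c(1)=0$.

The expectation $\mathbb E\prod_i\mathbb X(r_i)$ vanishes unless $\prod r_i=D^2$ is a square. If $D$ is squarefree, it equals the number of symmetric arrays $(d_{ij})_{i\ne j}$ with $r_i=\prod_jd_{ij}$. For other $D$, both quantities are at most $\tau(D)^{O(1)}$, where $\tau$ is the divisor function. The sum of $\tau(D)^{O(1)}/D$ over the relevant rough non-squarefree $D$ is $\ll n^{O(1)}/y$. Up to the last error term, the moment is therefore
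$$\sum_{(d_{ij})}\prod_ic\Bigl(\prod_jd_{ij}\Bigr).$$

Sort the arrays by the graph whose edges are the pairs with $d_{ij}>1$. Graphs with an isolated vertex contribute 0. Perfect matchings give the main term.

For any other graph, regard the factor at a vertex of degree $s$ as a tensor $c(d_1\cdots d_s)$, indexed by rough $d_i\in(1,LZ]$. Over this range $\sum1/d\ll n^{20}$. By (3.1), the tensor has $\ell^2$ norm $\ll n^{O(1)}\Pi^{1/2}|a|_2$.

The dual form of (3.1) is $\int_{\mathcal T}|\sum_d\xi_dd^{-1/2-it}|^2dt\ll\Pi\sum|\xi_d|^2$. Separating variables in $\omega$ by Fourier inversion, we deduce for unit vectors $\xi,\xi'$ that
$$\sum_{d,d'}\xi_d\xi'_{d'}c(dd'e)\ll e^{-1/2}\,\Pi|a|_\infty .$$
So if $s\ge2$, the tensor has norm $\ll n^{O(1)}\Pi|a|_\infty$ as an operator from one variable to the remaining variables.

Our graph has a vertex of degree at least 2. Sum first over one edge at this vertex, using the operator bound. Every remaining variable occurs in exactly two tensors. Repeated Cauchy–Schwarz then bounds the sum by the product of their $\ell^2$ norms. ∎

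## 4. Ballot estimates

Put $\theta=1/10$.

**Lemma 4.** *Let $S_j=\xi_1+\dots+\xi_j$, where the $\xi_j$ are independent and centred, with $E\xi_j^2\gg1$ and $Ee^{|\xi_j|}\ll1$. Let $s_n^2=ES_n^2$ and $E_a=\{S_j\le a\text{ for all }j\le n\}$. For $a,b,J\ge1$ and fixed $C\ge1$:*

1. $P(E_a)\asymp\min(1,a/\sqrt n)$.
2. $P(E_a,\ S_j\ge a-b)\ll ab^3j^{-3/2}(n-j+1)^{-1/2}$.
3. $P(E_a)=\sqrt{2/\pi}\,a/s_n+O(n^{-1/2})$ *if $a\le n^{1/3}$.*
4. *Each of the following events has probability $\ll aJ^{-1/10}n^{-1/2}$:*
$$E_a\cap\{\exists j\in[J,n]:S_j>a-Cj^\theta\},\qquad\{S_j\le a+j^\theta\ \forall j\le n,\ \max_{j\le n}S_j>a+J^\theta\}.$$

*Proof.* (1) Let $\tau$ be the first time that $S_j>a$, and let $D=(S_\tau-a)1_{\tau\le n}$ be the overshoot. By Berry–Esseen, from any position above $a-b$ the walk passes $a$ within $O(b^2)$ steps with probability at least $1/3$. So its expected time above $a-b$ before $\tau\wedge n$ is $O(b^2)$. Hence $ED^2\ll\sum_{b\ge1}b^2e^{-b/2}\ll1$.

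Optional stopping gives $E[(a-S_n)1_{E_a}]=a+ED$. By Harris's inequality, the left side is at least $P(E_a)E(a-S_n)^+\gg\sqrt nP(E_a)$; this step is from [DSW]. This proves the upper bound. The lower bound follows from
$$a^2\le P(E_a)E(a-S_{\tau\wedge n})^2\ll P(E_a)\bigl(a^2+E(\tau\wedge n)\bigr)\ll P(E_a)(a^2+a\sqrt n).$$

(2) Split $[1,j]$ into thirds. The first third stays below $a$. The last third, reversed and negated, stays below $b$. Given these, the middle third must land in an interval of length $b$. After time $j$, the increments stay below $b$. Multiply the bounds from (1) and Berry–Esseen.

(3) We have $E\operatorname{sgn}(a-S_n)=P(E_a)+E[\operatorname{sgn}(a-S_n)1_{\tau\le n}]$, where $\operatorname{sgn}0=1$. Berry–Esseen evaluates the left side as $\sqrt{2/\pi}\,a/s_n+O(n^{-1/2})$. It bounds the last term by
$$\ll\sum_{j\le n}E[(1+D)1_{\tau=j}](n-j+1)^{-1/2}.$$
The terms $j\le n/2$ give $O(n^{-1/2})$. By (2) at time $j-1$, we have $E[(1+D)1_{\tau=j}]\ll aj^{-3/2}$, so the other terms give $O(a/n)$.

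(4) For the first event, sum (2) with $b=Cj^\theta$. For the second, the maximum occurs at some $j>J$; apply (2) with $a+j^\theta$ and $b=j^\theta$. Both sums are $\ll a\sum_{J\le j\le n}j^{-11/10}(n-j+1)^{-1/2}$. ∎

In both settings define
$$Y_j(t)=\sum_{p\le y_j}\Bigl(\frac{\lambda(p)\cos(t\log p)}{\sqrt p}+\frac{(\lambda(p)^2-2)\cos(2t\log p)}{2p}\Bigr),$$
$$\alpha(t)=\max_{1\le j\le n}(Y_j-j-j^\theta),\qquad\beta_i(t)=\max_{1\le j\le i}(Y_j-j+j^\theta),\qquad\beta=\beta_n.$$
In the model, $M_j\asymp e^{2Y_j-j}$, $M_n=\Pi|F|^2$ and $\mathbb EM_j=1$.

Let $Q_t$ be the probability measure $M_n(t)\,d\mathbb P$. Under $Q_t$, the $\mathbb X(p)$ are independent, with relative densities $1+2\mathbb X(p)\cos(t\log p)/\sqrt p+O(1/p)$. Hence
$$Y_j-j=S_j+\sum_{p\le y_j}\frac{\cos(2t\log p)}{2p}+O(1),$$
where $S_j$ is a centred walk with uniformly subgaussian increments. The prime $p$ contributes $\cos^2(t\log p)/p+O(p^{-3/2})$ to its variance. This contribution also has a positive lower bound depending only on $p$.

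The prime number theorem gives
$$\sum_{y_{j-1}<p\le y_j}p^{-1-2it}=\int_{e^{j-1}}^{e^j}e^{-2itu}\frac{du}u+O\bigl((1+|t|)\exp(-ce^{j/2})\bigr).\tag{4.1}$$
Let $\mathcal K$ denote a fixed compact subset of $\mathbb R\setminus\{0\}$. Uniformly for $t\in\mathcal K$, Lemma 4 applies, $Y_j-j=S_j+O(1)$, and $s_n^2\sim n/2$.

**Lemma 5.**

*(a) If $t\in\mathcal T$ and $A\ge\log(3+|t|)$, then $Q_t(\alpha\le A)\ll A/\sqrt n$.*

*(b) There is $B_0\ge1$ such that $Q_t(\beta\le B)\gg B/\sqrt n$ for $t\in\mathcal K$ and $B_0\le B\le\sqrt n$.*

*(c) For fixed $A$, $\sqrt n\,Q_t(\alpha\le A,\ \beta>B)\to0$ as $B\to\infty$, uniformly in $n$ and $t\in\mathcal K$.*

*Proof.* (a) By (4.1), there is $j_0\ll1+\log\log(3+|t|)$ such that the increments after $j_0$ have variance $\gg1$, and $Y_j-j\ge S_j-O(j_0)$. Condition on $S_{j_0}$, whose mean absolute value is $O(A)$. Then apply Lemma 4(1) and the second event of 4(4), with $J=1$.

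(b) Take $J$ to be a large constant and $a=B-J^\theta-O(1)$. Remove the first event of 4(4) from $E_a$. What remains has probability $\gg a/\sqrt n$ and implies $\beta\le B$.

(c) Take $a=A+O(1)$. Discarding the second event of 4(4) puts us in $E_{a'}$, where $a'=a+J^\theta$. Discarding the first event, with parameters $a',J'$, then gives $\beta\le a'+J'^\theta+O(1)$. Choose first $J$ and then $J'$ large. ∎

## 5. The truncated mass

Let $\rho\ge0$ be bounded and supported in $\mathcal K$. Put $h_0(v)=\min(1,(1-v)^+)$ and
$$V^B=V_n^B=\sqrt n\int\rho M_n\,h_0(\beta-B)\,dt\qquad(B\ge1).$$

**Lemma 6.** *We have $\|V_n^B\|_\nu\ll\nu e^{2B}$, uniformly in $n$, $B$ and $\nu\ge1$. For fixed $B$, the sequence $V_n^B$ converges in $L^1$.*

*Proof.* We use Pisier's Gaussian inequality [P]: $\|g-\mathbb Eg\|_\nu\le C\sqrt\nu\,\||\nabla g|\|_\nu$ for Lipschitz $g$, with $C$ absolute. It also holds for functions of the $\mathbb X(p)$, because the semicircle law is a Lipschitz image of the Gaussian law.

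Let $\mathcal F_j$ be generated by the primes up to $y_j$, with $\mathcal F_0$ trivial. Put
$$b_j(t)=\rho M_j\sqrt n\,Q_t(\beta\le B+1\mid\mathcal F_j).$$
Then $|b_j|_1\le\mathbb E[V^{B+1}\mid\mathcal F_j]$.

Where $b_j\ne0$, we have $d:=B+1+j-j^\theta-Y_j\ge0$ and $M_j\ll e^{j+2B-2j^\theta-2d}$. By Lemma 4(1), the conditional probability is $\ll(1+d)/\sqrt{n-j+1}$. Since $n/(n-j+1)\le j$, it follows that
$$|b_j|_\infty\ll\sqrt j\,e^{j+2B-2j^\theta}.$$

Given $\mathcal F_{j-1}$, write $\mathbb E[V^B\mid\mathcal F_j]=\int\rho M_ju_t(Y_j(t))\,dt$. Here $u_t$ is Lipschitz. Almost everywhere, both $|u_t|$ and $|u_t'|$ are at most $\sqrt nQ_t(\beta\le B+1\mid\mathcal F_j)$. For $p$ in the $j$-th block of primes, the derivative of this integral with respect to $\mathbb X(p)$ is therefore
$$p^{-1/2}\int b(t)\cos(t\log p)\,dt+O(|b_j|_1/p),$$
where $b=\rho M_j(2u_t+u_t')$ is independent of $p$ and $|b|\le3b_j$.

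By (3.1), or trivially for bounded $j$, the squared gradient is
$$\ll e^{-j}|b_j|_2^2\ll e^{2B-j^\theta}\,\mathbb E[V^{B+1}\mid\mathcal F_j].$$
Applying Pisier's inequality conditionally gives, uniformly for $\nu\ge2$,
$$\bigl\|\mathbb E[V^B\mid\mathcal F_j]-\mathbb E[V^B\mid\mathcal F_{j-1}]\bigr\|_\nu\ll\sqrt\nu\,e^{B-j^\theta/2}\,\|V^{B+1}\|_{\nu/2}^{1/2}.\tag{5.1}$$
Lemma 5(a) gives $\mathbb EV^B\ll B$. Hence $\|V^B\|_\nu\ll B+\sqrt\nu e^B\|V^{B+1}\|_{\nu/2}^{1/2}$. The moment bound follows by induction over $\nu=1,2,4,\dots$, for all $B$ at once.

For convergence, (5.1) lets us replace $V^B_n$ by $\mathbb E[V^B_n\mid\mathcal F_J]$. The error tends to 0 as $J\to\infty$, uniformly in $n$. Next replace $h_0(\beta-B)$ by
$$h_0(\beta_J-B)\,1\{Y_j-j\le B+1\text{ for }J<j\le n\}.$$
By the first event of 4(4), this costs $O_B(J^{-1/10})$ in $L^1$.

By 4(3), for $n$ large in terms of $J$ and $B$, the resulting conditional expectation is
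$$\int\rho M_Jh_0(\beta_J-B)\Bigl(\frac2{\sqrt\pi}(B+1+J-Y_J)+O(1)\Bigr)dt.$$
The main term does not depend on $n$. The error has mean $O_B(J^{-1/2})$ by 4(1). So $V_n^B$ is Cauchy in $L^1$. ∎

## 6. Polynomial barriers and the upper bound

In the model, Hoeffding's inequality gives $\|Y_j\|_\nu\ll n+\sqrt{\nu n}$, uniformly in $\nu$. It also gives $\|e^{|Y_j|}\|_\nu\le e^{O(n)}$ for fixed $\nu$.

**Lemma 7.** *There is an $O(n^2)$-Lipschitz function $h:\mathbb R\to[0,1]$, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$, with the following property. For any reals $b_j$, the function $H=\prod_{j\le n}h(Y_j(t)-b_j)$ satisfies*
$$|H-\tilde H|\le\Delta,$$
*where $\tilde H$ and $\Delta$ are real polynomials of degree at most $K$ in the $Y_j(t)$. Each fixed norm $\|\Delta\|_\nu$ is negligible, uniformly in $t$ and the $b_j$.*

*Proof.* Let $\psi(v)$ be the mass of $[v-\frac12,\infty)$ under the probability density proportional to $(\sin(8u)/8u)^{2n^2}$. Then $0\le\psi\le1$ on $\mathbb R$, and $\psi$ has exponential type $16n^2$. It is within $\varepsilon=e^{-n^2}$ of 1 for $v\le0$, and within $\varepsilon$ of 0 for $v\ge1$. Let $h$ be $(\psi-\varepsilon)/(1-2\varepsilon)$, clipped to $[0,1]$.

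Take the Taylor polynomial of degree $K-1$ of $z\mapsto\prod_j\psi(zY_j-b_j)$ at 0, and let $\tilde H$ be its value at $z=1$. By Bernstein's inequality, we may take
$$\Delta=n\varepsilon+\frac1{K!}\Bigl(256n^5\sum_jY_j^2\Bigr)^{K/2}.$$
The last term has norm at most $(C_\nu n^{7/2}K^{-1/2})^K$, which is negligible. ∎

For $1\le A\le\sqrt n$, put $A(t)=A+\log(3+|t|)$ and
$$\mathcal G_A=\{\alpha(t)\le A(t)\text{ for all }t\in\mathcal T\}.$$

**Lemma 8.** *In both settings, $\mathbf P(\mathcal G_A^c)\ll e^{-2A}$.*

*Proof.* Let $g(t)=\sum_{i\le K}Y_j(t)^i/i!$. In the model, $g$ and $g'$ differ negligibly in $L^2$ from $e^{Y_j}$ and $e^{Y_j}Y_j'$.

Under $Q_t$, the contribution of $p$ to $Y_j'$ has mean $O(\log p/p)$ and variance $O(\log^2p/p)$. Hence $Q_t[(Y_j')^2]\ll e^{2j}$. By (2.1), $\mathbf Eg^2\ll e^j$ and $\mathbf E(g')^2\ll e^{3j}$.

On a unit interval $J$, we have $\sup_Jg^2\le\int_J(g^2+2|gg'|)$. If $0\le b\le K/10$, then $Y_j>b$ implies $g\ge e^b/2$. Thus $\mathbf P(\sup_JY_j>b)\ll e^{2j-2b}$. Take $b=j+j^\theta+\min_JA(t)$ and sum over $j$ and $J$. ∎

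Fix a smooth even function $\chi:\mathbb R\to[0,1]$, compactly supported away from 0. Let $1\le B\le\sqrt n$. From now on, $H$ and $\tilde H$ correspond to $b_j=j-j^\theta+B$, so that $1_{\beta\le B}\le H\le1_{\beta\le B+1}$. Define
$$R=I[\tilde F\tilde H\chi\phi],\qquad a=FH\chi\phi,\qquad U_n=\sqrt n\,\sigma(a,a),$$
where $\sigma$ averages only over the large primes.

The polynomial $R$ is real and has length at most $LZ^2$. In the model, $R-I[a]$ is negligible in every $L^\nu$. Also $\Pi|a|_\infty\ll e^{B-n^\theta}$ and $\sqrt n\,\Pi|a|_2^2\ll V^{B+1}$, with $\rho=\chi$. Conditioning on the small primes, Lemmas 2, 3, 5 and 6 give
$$\mathbb EU_n\ll B,\qquad\|U_n\|_\nu\le C\nu e^{2B},\qquad\mathbb E(n^{1/4}R)^\nu=\mu_\nu\mathbb EU_n^{\nu/2}+O(e^{\nu B}/n),\tag{6.1}$$
with $C$ independent of $\nu$.

Since $\mathbb E|F'|^2\ll\log^3y$ and $|H'|\ll n^2\sum_j|Y_j'|$, we also have
$$\mathbb E\,\Pi|a'|_2^2\ll n^4\log^2y\ll n^{-32}\log^2Z.\tag{6.2}$$

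**Lemma 9.** *In both settings, $\mathbf E[1_{\mathcal G_A}(T-R)^2]\ll\mathcal E+n^{-2}$, with a constant independent of $\chi$, where*
$$\mathcal E=\int_{\mathcal T}Q_t\bigl(\alpha\le A(t)+1\text{ and }(\chi(t)\ne1\text{ or }\beta>B)\bigr)\frac{dt}{1+t^2}.$$

*Proof.* Let $H_+,\tilde H_+$ correspond to $b_j=j+j^\theta+A(t)$. By Lemma 1, we may replace $T-R$ by $I[\tilde F\phi1_{\mathcal T}(1-\chi\tilde H)]$.

On $\mathcal G_A$ we have $|1-\tilde H_+|\le\Delta$. So inserting the factor $\tilde H_+$ changes this integral by at most $\int_{\mathcal T}|\phi\tilde FG(1-\chi\tilde H)\Delta|\,dt$. This is negligible in $L^2$, by Minkowski's inequality, (2.1), and Hölder's inequality in the model.

Now drop $1_{\mathcal G_A}$, pass to the model by (2.1), and remove the tildes. By Lemma 2, what remains is $\ll\int_{\mathcal T}|\phi|^2Q_t[(1-\chi H)^2H_+^2]\,dt\ll\mathcal E$. ∎

**The upper bound.** Take $\chi=0$. Lemmas 9 and 5(a) give $\mathbf E1_{\mathcal G_A}T^2\ll A/\sqrt n$. This estimate and Lemma 8 remain true for $A>\sqrt n$ if $\mathcal G_A$ is then taken to be the whole space.

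For $q<1$, put $A_i=i/(1-q)$ and $\mathcal G_0=\emptyset$. As in [H1], Hölder's inequality gives
$$\mathbf E|T|^{2q}\le\sum_{i\ge0}\mathbf P(\mathcal G_{A_i}^c)^{1-q}\bigl(\mathbf E1_{\mathcal G_{A_{i+1}}}T^2\bigr)^q\ll\bigl((1-q)\sqrt n\bigr)^{-q}.\tag{6.3}$$
Together with $\mathbf ET^2\ll1$, this proves the upper bound in Theorem 1.

## 7. Proof of Theorem 2

Call a random variable *small* if it tends to 0 in probability when we let $n\to\infty$, then $B\to\infty$, then let $\{\chi=1\}$ exhaust $\mathbb R\setminus\{0\}$. For fixed $A$, Lemma 5(a),(c) shows that $\sqrt n\,\mathcal E\to0$ in this iterated limit. Hence $n^{1/4}(T-R)$ is small, by Lemmas 8 and 9.

Likewise, if $1_{\beta\le B}\le\eta(t)\le1$, then
$$V_n-\frac{\sqrt n}{2\pi}\int\chi^2\varphi^2M_n\eta\,dt\tag{7.1}$$
is small. Indeed, it is nonnegative, and its expectation on $\mathcal G_A$ is $\ll\sqrt n(\mathcal E+e^{-n})$.

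Take $\eta=h_0(\beta-B)$. By Lemma 6, $V_n$ is Cauchy in probability. Call its limit $V$.

Lemmas 5(a) and 8 give $\mathbb P(V>u)\ll e^{-2A}+A/u$ for all $A\ge1$. Thus $\mathbb EV^q<\infty$ for $0<q<1$. Lemmas 5(b) and 6 give $\mathbb P(V>0)>0$. Changing finitely many $\mathbb X(p)$ alters every $V_n$ by a bounded factor, so Kolmogorov's zero–one law gives $V>0$ almost surely.

Next take $\eta=H^2$ in (7.1). By (3.2), (6.2) and $|\phi|\to\varphi$, the difference $U_n-V$ is small.

Fix $B$ and $\chi$. If $L=N^{o(1)}$, every fixed power of $R$ has length $N^{o(1)}$. So (2.1) shows that the moment formula in (6.1) also holds in the family.

Along any subsequence on which $U_n\Rightarrow U$, the moments of $n^{1/4}R$ therefore tend to those of $\sqrt U\mathcal N$, with $\mathcal N$ independent of $U$. These moments determine the law, because $\|\sqrt U\mathcal N\|_\nu=O(\nu)$. So $n^{1/4}R$ and $\sqrt{U_n}\mathcal N$ have the same subsequential limit laws.

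Since $n^{1/4}(T-R)$ and $U_n-V$ are small, it follows that $n^{1/4}T\Rightarrow\sqrt V\mathcal N$. Finally, $n\sim\log\log L$, and (6.3) with a larger exponent gives uniform integrability of $|n^{1/4}T|^{2q}$. ∎

## 8. The lower bound

Fix $\chi$ equal to 1 on $[1,2]$, and let $B_0\le B\le\sqrt n$. By Lemma 1, (2.1), (3.2), (6.2) and Lemma 5(b),
$$\mathbb E_NTR=\frac1{2\pi}\int|\phi|^2\chi\,Q_t[H]\,dt+O(1/n)\gg B/\sqrt n.$$
By (2.1) and (6.1), $\mathbb E_NR^2\ll B/\sqrt n$.

**Proposition 10.** *There is a real polynomial $R'$ such that $\mathbb E_N(R-R')^2$ is negligible and $\mathbb E_NR'^4\ll e^{4B}/n$.*

We prove this in §9. For $2/3\le q\le1$, take $B=\min(\sqrt n,B_0/(1-q))$. Hölder's inequality gives
$$\mathbb E_N|T|^{2q}\ge\frac{(\mathbb E_NTR')^{2q}}{(\mathbb E_NR'^2)^{3q-2}(\mathbb E_NR'^4)^{1-q}}\gg\Bigl(\frac B{\sqrt n}\Bigr)^q,$$
which is the required bound.

Combine the lower bound at $q=2/3$ with the upper bound at $q=3/4$. The Paley–Zygmund argument gives $\mathbb P_N(|T|\ge cn^{-1/4})\ge c$. This also covers $q<2/3$.

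**Bounded $L$.** We claim that $T$ can be approximated arbitrarily well in $L^2$, for large $N$, by polynomials $P$ of bounded length with bounded coefficients and $\|P\|_2\ge c$. Here $c>0$ does not depend on the accuracy.

For bounded $x$, simply truncate. Otherwise use the proof of Lemma 1 with a small fixed $\varepsilon$, and then truncate. In this case
$$w^*(v)=2\pi\int_0^\infty\tilde w(u)J_{k-1}(4\pi\sqrt{uv})\,du.$$
As $\varepsilon\to0$, this tends uniformly to $w_2(v)$ if $w=w_2$, and to $\frac{2\pi}v\int_0^vJ_{k-1}(4\pi\sqrt u)\,du$ if $w=w_1$. The last integrand has constant sign on arbitrarily long intervals. So neither limit vanishes at all the points $m/L$, and compactness in $L$ gives the claim.

For a good enough approximation, (2.1) gives $\mathbb E_NTP\gg1$. Since $P$ is bounded, $\mathbb E_N|T|\gg1$. As $\mathbb E_NT^2\ll1$, Paley–Zygmund completes the proof of Theorem 1.

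## 9. Proof of Proposition 10

If $L\le N^{1/2-1/\log\log N}$, then $R^2$ has length at most $L^2Z^4\le N/\log N$. We may then take $R'=R$, by (2.1) and (6.1).

From now on, therefore, $L=N^{1/2+o(1)}$ and $y^K=N^{o(1)}$. In $\mathbb R^4$, put
$$v_1=(-1,0,1,0),\qquad v_2=(-1,0,0,1),\qquad v_3=(0,0,1,-1).$$

**Lemma 11.** *For every sufficiently small fixed $\delta>0$, the following holds. Let $\Omega$ be a sum of $O(1)$ products $\prod_{i\le4}\Omega_i(z_i)$, where $\Omega_i$ is supported in $|z-\frac12\log N|\le\delta\log N$ and $\Omega_i^{(J)}\ll_J1$. Suppose that $\Omega$ has integral zero along every line parallel to $v_1$, $v_2$ or $v_3$. Then, for $l\le N^\delta$,*
$$(\mathbb E_N-\mathbb E)\Bigl[\lambda(l)\sum_{\mathbf m}\frac{\lambda(m_1)\cdots\lambda(m_4)}{\sqrt{m_1\cdots m_4}}\,\Omega(\log m_1,\dots,\log m_4)\Bigr]\ll N^{-\delta}.$$

*Proof.* **Step 1: the trace formula.** By (2.3), restoring the oldforms and removing the normalization of the harmonic measure costs $N^{-1+O(\delta)}$.

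Apply the Hecke relations to $\lambda(m_1)\lambda(m_2)$ and $\lambda(m_3)\lambda(m_4)$, extracting common divisors $d,d'$. Multiply the second resulting polynomial by $\lambda(l)$. We obtain, with weight $1/(dd')$, two polynomials of lengths $N^{1+2\delta}/d^2$ and $N^{1+3\delta}/d'^2$. Their coefficient norms are $N^{o(1)}$.

The diagonal of Petersson's formula is exactly the model expectation. It remains to bound the Kloosterman terms.

We use Deshouillers–Iwaniec [DI, Theorem 9] with Selberg's eigenvalue bound. For a smooth dyadic weight $W$ and $\Xi=\sqrt{MM'}/(CN)\le1$, it gives
$$\sum_{m\sim M,\,m'\sim M'}a_mb_{m'}\sum_cW\Bigl(\frac cC\Bigr)\frac{S(m,m';cN)}{cN}J_{k-1}\Bigl(\frac{4\pi\sqrt{mm'}}{cN}\Bigr)$$
$$\ll_\varepsilon(CN)^\varepsilon\,\Xi^{1/2}\Bigl(1+\sqrt{M/N}\Bigr)\Bigl(1+\sqrt{M'/N}\Bigr)\|a\|_{\ell^2}\|b\|_{\ell^2}.$$
So the ranges with $dd'C>N^{20\delta}$ contribute $O(N^{-\delta})$.

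In the other ranges, expand $\lambda(l)\lambda(m_3m_4)$ and use
$$1_{s\mid m_3m_4}=\sum_{s_3s_4=s}\ \sum_{g\mid s_4}\mu(g)\,1_{s_3g\mid m_3}\,1_{s_4\mid m_4}.\tag{9.1}$$
We are left with $N^{O(\delta)}$ sums, with bounded coefficients, of the form
$$\Sigma=\frac1{cN}\sum_{\mathbf m}\frac{S(m_1m_2,l'm_3m_4;cN)}{\sqrt{m_1\cdots m_4}}\,\Omega^*(\log\mathbf m),\qquad c,l'\le N^{O(\delta)}.$$
Here $\Omega^*$ is a translate of $\Omega$ times a Bessel factor. That factor depends only on $z_1+\dots+z_4$, so $\Omega^*$ retains the three vanishing properties. It suffices to prove $\Sigma\ll N^{-1/20+O(\delta)}$.

**Step 2: Poisson summation.** As in [DFI], summation in $m_1,m_2$ turns the Kloosterman sum into a Ramanujan sum:
$$\Sigma=\frac1{(cN)^2}\sum_{h_1,h_2\in\mathbb Z}\ \sum_{m_3,m_4}r_{cN}(D)\,\Theta(h_1,h_2,m_3,m_4),\qquad D=l'm_3m_4-h_1h_2,$$
$$\Theta(h_1,h_2,x_3,x_4)=\iint\frac{\Omega^*(\log\mathbf x)}{\sqrt{x_1\cdots x_4}}\,e\Bigl(-\frac{h_1x_1+h_2x_2}{cN}\Bigr)dx_1\,dx_2 .$$
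We have $\Theta\ll N^{O(\delta)}$, and each differentiation gains $N^{-1/2+O(\delta)}$. Also, $\Theta$ decays rapidly once some $|h_i|$ exceeds $N^{1/2+O(\delta)}$.

Substituting $x_1\mapsto x_1/s$, the conditions for $v_1$ and $v_2$ give
$$\int_0^\infty\Theta(sh_1,h_2,sx_3,x_4)\,ds=\int_0^\infty\Theta(sh_1,h_2,x_3,sx_4)\,ds=0.\tag{9.2}$$
The condition for $v_3$ gives
$$\int_0^\infty\Theta(h_1,h_2,sx_3,x_4/s)\,\frac{ds}s=0.\tag{9.3}$$

Now $r_{cN}(D)=r_c(D)(N1_{N\mid D}-1)$. For the term $-1$, apply Poisson summation to $m_3,m_4$ modulo $c$. The zero frequency vanishes by (9.3), and the others contribute $O(N^{-10})$.

It remains to show that, for each integer $|b|\le N^{O(\delta)}$,
$$\sum_{D=bN}\Theta\ll N^{19/20+O(\delta)}.\tag{9.4}$$

**Step 3: $b=0$.** We may assume $|h_2|=N^{1/2+O(\delta)}$. Fix $h_2$ and eliminate $h_1$. The weight $\Theta(l'm_3m_4/h_2,h_2,m_3,m_4)$ is smooth at scale $N^{1/2-O(\delta)}$. By (9.2), it has integral zero in each of $m_3,m_4$ separately.

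Apply (9.1) with $s=|h_2|/(h_2,l')$. If $s_3g\le N^{2/5}$ or $s_4\le N^{2/5}$, Poisson summation in the corresponding variable gives $O(N^{-10})$. Otherwise there are at most $N^{1/5+O(\delta)}$ pairs $(m_3,m_4)$. Summing over $h_2$ gives $N^{7/10+O(\delta)}$.

**Step 4: $b\ne0$.** By the divisor bound, the terms with $|h_2|\le N^{9/20}$ satisfy (9.4).

Fix a larger $|h_2|\le N^{1/2+O(\delta)}$ and eliminate $h_1$. The weight
$$\Theta\bigl((l'm_3m_4-bN)/h_2,\ h_2,\ m_3,\ m_4\bigr)$$
is smooth at scale $N^{9/20-O(\delta)}$. By (9.3), its integral over the plane is zero.

The condition $h_2\mid l'm_3m_4-bN$ is either insoluble or has the form $m_3m_4\equiv b'\pmod h$. Here $h=|h_2|/(h_2,l')$ and $(b',h)\le|b|$.

Apply Poisson summation modulo $h$. Only nonzero frequencies $(\nu_3,\nu_4)$ of size at most $N^{1/20+O(\delta)}$ matter. By Weil's bound, their complete exponential sums are
$$\sum_{g\mid(b',h,\nu_4)}g\,S(\nu_3,\nu_4b'/g^2;h/g)\ll h^{1/2}N^{1/40+O(\delta)}.$$
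Each $h_2$ therefore contributes
$$\ll h^{-3/2}N^{1+1/10+1/40+O(\delta)}\ll N^{9/20+O(\delta)}.$$
Summing over $h_2$ proves (9.4). ∎

### A proxy with a functional equation

Fix such a $\delta<1/10$ and put $\eta=\delta/3$. For $N^{1/3}\le X\le N^{2/3}$ and integrable $g$, define
$$R(g,X)=\frac1{2\pi}\int\sum_{m\le XN^{\eta/10}}\frac{\lambda(m)}{\sqrt m}\Bigl(\frac Xm\Bigr)^{it}\tilde H(t)g(t)\,dt.$$
This is a polynomial of length $XN^{\eta/10+o(1)}$.

Put $g_0=\chi\phi$. For any function $g$, put $g^*(t)=\gamma(\frac12+it)g(-t)$, and define $g^\flat$ by $\widehat{g^\flat}(u)=\hat g(u)\omega(u/\log y)$. Both $g_0$ and $g_0^*$ are bounded and supported in $\operatorname{supp}\chi$, and their derivatives are $n^{O(1)}$. So $|g-g^\flat|_1$ is negligible for $g\in\{g_0,g_0^*\}$.

Let $I_X$ denote $I$ with $X$ in place of $L$ in the definition of $G$. Suppose $g\in\{g_0,g_0^*\}$ and $|g_1-g|_1$ is negligible. We claim that, in the model,
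$$\|R(g_1,X)-I_X[FHg]\|_4\ \text{ is negligible}.\tag{9.5}$$

By Minkowski's inequality, it suffices to compare $R(g^\flat,X)$ with $I_X[\tilde F\tilde Hg^\flat]$. The Fourier transform of $\tilde Hg^\flat$ is supported in $|u|\le(2K+1)\log y$. So only integers within a factor $y^{2K+1}$ of $X$ contribute to either expression. On these integers the coefficients agree, unless the smooth part exceeds $y^K$. Those terms are negligible by (2.4) and interpolation. This proves (9.5).

The proof of (6.1) applies unchanged to $I_X[FHg]$. Hence
$$\|R(g_1,X)\|_4^4\ll e^{4B}/n.\tag{9.6}$$

Now fix $g=g_0^\flat$ and put $R'=R(g,L)$. By (9.5) and (2.1), $\mathbb E_N(R-R')^2$ is negligible.

The function $g$ is entire, with $g(t)\ll_Jy^{1+|\Im t|}(1+|t|)^{-J}$. By the support of $\hat g$,
$$R(g,X)=\frac1{2\pi}\int L(f,\tfrac12+it)\tilde H(t)g(t)X^{it}\,dt$$
exactly. Apply (2.5), noting that $\tilde H$ is even, and expand the dual $L$-function. Shifting the contour far to the right disposes of the terms $m>N^{1+\eta/10}/X$. Thus
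$$R(g,X)=\epsilon_fR(g^*,N/X)+O(N^{-10}).\tag{9.7}$$

### Finite differences

For $u\in[-2\eta,2\eta]^4$, put
$$\mathcal M(u)=\mathbb E_N\prod_{i=1}^4R(g,LN^{u_i}),$$
and let $\mathcal M^0(u)$ be the same expectation in the model. By (9.6), $\mathcal M^0(u)\ll e^{4B}/n$.

Suppose that at least two coordinates satisfy $|u_i|\ge\eta$. Apply (9.7) to each factor with $u_i>0$. The $i$-th factor then has length $N^{1/2-|u_i|+\eta/10+o(1)}$. So the four factors can be grouped into two products, each of length at most $N^{1-\eta/2}$. Cauchy–Schwarz, (2.1) and (9.6) give
$$\mathcal M(u)\ll e^{4B}/n.\tag{9.8}$$

By its construction, $\tilde H(t)=\sum c_{l,s}\lambda(l)e^{its}$ is a finite sum in which $l$, $e^{|s|}$ and $\sum|c_{l,s}|$ are all at most $y^{O(K)}=N^{o(1)}$. Insert this expansion into
$$\sum_{S\subseteq\{1,2,3\}}(-1)^{|S|}\,(\mathcal M-\mathcal M^0)\Bigl(\eta\sum_{j\in S}v_j\Bigr).\tag{9.9}$$
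This gives a combination of the expressions in Lemma 11, with total coefficient size $N^{o(1)}$. Each weight $\Omega$ is obtained from a product of four translates of $\hat g(-z_i)$ by taking finite differences in the directions $v_1,v_2,v_3$. It therefore has the required vanishing integrals. So (9.9) is $O(N^{-\delta/2})$.

For every nonempty $S$, the integer vector $\sum_{j\in S}v_j$ has at least two nonzero coordinates. Thus (9.8) applies to all seven shifted moments. Solving (9.9) for the remaining term gives
$$\mathbb E_NR'^4=\mathcal M(0)\ll e^{4B}/n.$$
This proves Proposition 10, and completes the proof of Theorem 1. ∎
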